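# Exact contraction exponents for Dirichlet mixtures of normals, and the cost of modelling the covariates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the posterior contraction exponent of three Dirichlet process mixtures of normals at every bounded, light-tailed density. Posterior contraction, accuracy of the Bayes estimator, the prior mass condition and a deterministic approximation property are shown to be equivalent, up to logarithms. It follows that the standard normal–inverse-Wishart mixture is polynomially suboptimal over every class of such densities with polynomial metric entropy. Its exact rate over β-Hölder densities on ℝᵈ is $n^{-\beta/(2\beta+d+2)}$. One scalar hyperprior strictly improves its exponent at every density where that exponent lies in $(0,1/2)$. We also answer a question of Norets and Pati: a mixture for the joint density need not attain the optimal rate for the conditional density, even when the response is standard normal and independent of the covariates.

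## 1. Background

The best known results on smooth densities are upper bounds. All rates below are up to logarithms. The number $\kappa$ describes the prior's tail at small scales and equals 2 for the inverse gamma and inverse Wishart laws.

* **Common covariance.** Kruijer, Rousseau and van der Vaart (2010) and Shen, Tokdar and Ghosal (2013) obtain $n^{-\beta/(2\beta+\max(d,\kappa))}$ for $\beta$-Hölder densities. This is minimax when $\kappa\le d$.
* **Component-specific covariances.** This is the usual choice in applications (Escobar and West, 1995). Canale and De Blasi (2017) obtain only $n^{-\beta/(2\beta+d+\kappa)}$. Naulet and Rousseau (2016) find a similar gap in regression and point to the lack of a lower bound. They, and Berenfeld, Rosa and Rousseau (2024), get better upper bounds for hybrid priors whose components share scales.
* **Conditional densities.** Norets and Pati (2017) obtain adaptive minimax rates with a mixture that does not model the covariates. Norets and Stenborg Petterson (2026) remove the logarithm for a series prior. Norets and Pati leave open whether a joint model, in the style of Müller, Erkanli and West (1996), can be optimal when the conditional density is smoother than the joint one. Wade et al. (2014) give finite-sample evidence against joint models.

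Matching lower bounds exist for Gaussian process priors (Castillo, 2008). To my knowledge it was not known whether any of the three suspected losses above is real. We prove that all three are.

## 2. Results

### Setting

Let $\phi_{\mu,\Sigma}$ be the normal density on $\mathbb R^d$, and let $\phi$ be the standard normal density in any dimension. Let $w_j=V_j\prod_{i<j}(1-V_i)$ with $V_j$ i.i.d. Beta$(1,\alpha)$. Independently, let $(\mu_j,\Sigma_j)$ be i.i.d. from a base measure $G$.

Put $\Lambda(\Sigma)=1+\|\Sigma^{-1}\|^{\kappa/2}$. We assume that, for some $\kappa,c,C>0$, we have $\int e^{c\Lambda(\Sigma)}dG<\infty$ and $G$ has a Lebesgue density at least
$$(1+\|\Sigma\|)^{-C}\exp\{-C(1+|\mu|)^C\Lambda(\Sigma)\}.$$
The conjugate normal–inverse-Wishart law and the product of a normal and an inverse Wishart law both satisfy this with $\kappa=2$.

We study three priors. Each comes with a *cost* for a finite mixture with $K$ atoms.

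| Prior | Random density | Cost |
|---|---|---|
| $\Pi_{\rm std}$ | $\sum_j w_j\phi_{\mu_j,\Sigma_j}$ | $\sum_{j\le K}\Lambda(\Sigma_j)$ |
| $\Pi_{\rm hier}$ | $\sum_j w_j\phi_{\mu_j,b\Sigma_j}$ | $K$ |
| $\Pi_{\rm com}$ | $\sum_j w_j\phi_{\mu_j,\Sigma}$ | $K+\Lambda(\Sigma)$, or $\infty$ if the covariances differ |

In $\Pi_{\rm hier}$, $b$ is an independent gamma variable. For a product base measure this is a hyperprior on the Wishart scale, of the kind used by Richardson and Green (1997). In $\Pi_{\rm com}$, the $\mu_j$ are i.i.d. from a nondegenerate normal law, and $\Sigma$ is drawn independently from the $\Sigma$-marginal of $G$.

The data $Z_1,\dots,Z_n$ are i.i.d. from a density $f_0$ in
$$\mathcal D=\Big\{f_0:\ \|f_0\|_\infty\le B,\ \int e^{|z|^\tau}f_0(z)\,dz\le B\Big\},$$
where $B<\infty$ and $0<\tau\le1$ are arbitrary. No smoothness or positivity is assumed. Write $P_0,E_0$ for probability and expectation under $f_0$, $\Pi_n$ for the posterior, $\hat f_n$ for the posterior mean, and $H(f,g)=\|\sqrt f-\sqrt g\|_2$. Define
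$$A(f_0,\varepsilon)=\inf\{\operatorname{cost}(f):\ f\text{ a finite normal mixture},\ H(f,f_0)\le\varepsilon\}.$$

**Conventions.** Throughout, $x_n\lesssim y_n$ means $x_n\le y_n(\log n)^C$ for some constant $C$ and all large $n$. An event holds *under the posterior* if its expected posterior probability tends to 1.

### The rate at every density

**Theorem 1.** Let $\Pi$ be any of the three priors, let $\mathcal F\subset\mathcal D$ be any set (a single density is allowed), and let $0<\rho<1/2$. The following are equivalent. Each statement is required uniformly over $f_0\in\mathcal F$ as $n\to\infty$, with $\varepsilon_n=n^{-\rho}(\log n)^t$ for some $t\ge0$ that may depend on the statement.

1. $E_0\Pi_n\{H(f,f_0)>\varepsilon_n\}\to0$.
2. $E_0H^2(\hat f_n,f_0)\le\varepsilon_n^2$.
3. $\Pi\{H(f,f_0)\le\varepsilon_n\}\ge e^{-n\varepsilon_n^2}$.
4. $A(f_0,\varepsilon_n)\le n\varepsilon_n^2$.

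When these hold, we say that $\Pi$ *attains* $\rho$ on $\mathcal F$. The supremum of the exponents attained at $f_0$ (zero if there are none) is therefore exactly
$$\rho(f_0)=\frac1{2+a(f_0)},\qquad a(f_0)=\limsup_{\varepsilon\to0}\frac{\log A(f_0,\varepsilon)}{\log(1/\varepsilon)}.$$

The main new point is necessity. The mechanism is general, and it is easiest to see for the Kullback–Leibler neighbourhoods $\mathcal K(\varepsilon)$ of Ghosal, Ghosh and van der Vaart (2000). Suppose the posterior of any fixed prior concentrates on $\mathcal K(n^{-\rho})$. Their Lemma 8.1 bounds the marginal likelihood ratio below by $\Pi(\mathcal K(\varepsilon))e^{-2n\varepsilon^2}$, except with probability $1/(n\varepsilon^2)$. With $m=\lceil n/2\rceil$, this forces
$$\Pi(\mathcal K(n^{-\rho}))\ge\tfrac12\,\Pi(\mathcal K(m^{-\rho}))\,e^{-2nm^{-2\rho}}$$
for large $n$. Iterating gives the prior mass condition $\Pi(\mathcal K(n^{-\rho}))\ge e^{-Cn^{1-2\rho}}$.

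### The standard prior is dominated

**Theorem 2.** Suppose $\Pi_{\rm std}$ attains $1/(2+a)$ on $\mathcal F\subset\mathcal D$, where $a>0$. Put $a'=ad/(d+\kappa)$. Then:

(a) $\Pi_{\rm hier}$ attains $1/(2+a')$ on $\mathcal F$.

(b) The Hellinger $\varepsilon$-entropy of $\mathcal F$ is at most $\varepsilon^{-a'}$ times a power of $\log(1/\varepsilon)$.

By (a), $\rho_{\rm hier}(f_0)>\rho_{\rm std}(f_0)$ at **every** $f_0\in\mathcal D$ with $0<\rho_{\rm std}(f_0)<1/2$.

For (b), take any class $\mathcal F\subset\mathcal D$ with entropy of order $\varepsilon^{-q}$, $q>0$. Some estimator achieves the exponent $1/(2+q)$ on it (Birgé, 1983). By (b), $\Pi_{\rm std}$ attains no exponent above $1/(2+q+q\kappa/d)$.

### Hölder densities

Let $\mathcal H^\beta(L_0)$ be the set of densities $r\phi$ with $\|r\|_{C^\beta(\mathbb R^d)}\le L_0$ and $r\ge1/L_0$.

Write $z=(y,x)$, where $y$ is the first coordinate. Fix a nonzero $\psi\in C_c^\infty((0,1)^d)$ with $\int\psi(y,x)\,dy=0$ for all $x$. For independent random signs $\xi_{jk}$, put
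$$f_\xi(z)=\phi(z)+\delta_0\sum_{j\ge1}j^{-2}2^{-j\beta}\sum_{k\in\{0,\dots,2^j-1\}^d}\xi_{jk}\,\psi(2^jz-k).$$
For small $\delta_0>0$, every $f_\xi$ lies in $\mathcal H^\beta(2)$.

For $d\ge2$, let $g_0$ be the true density of $x$. We use the conditional loss of Norets and Pati,
$$d_1(f,f')=\iint|f(y|x)-f'(y|x)|\,g_0(x)\,dy\,dx .$$

**Theorem 3.** Let $\beta>0$ and $\rho=\beta/(2\beta+D)$, where
$$D=d+\kappa\ \text{ for }\Pi_{\rm std},\qquad D=d\ \text{ for }\Pi_{\rm hier},\qquad D=\max(d,\kappa)\ \text{ for }\Pi_{\rm com}.$$
Then $\Pi$ attains $\rho$ on $\mathcal H^\beta(L_0)$. For almost every $\xi$, when $f_0=f_\xi$,
$$n^{-\rho}\lesssim\|f-f_0\|_1\lesssim n^{-\rho}\quad\text{under the posterior.}$$
For $d\ge2$ the same two bounds hold for $d_1(f,f_0)$.

The lower bounds hold at a fixed density and along the whole sequence of sample sizes. By Theorem 1, the Hellinger risk of the posterior mean has no better exponent. For example, at these twice differentiable densities on $\mathbb R$, the conjugate mixture converges at rate $n^{-2/7}$, while the minimax rate is $n^{-2/5}$.

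### Joint versus conditional modelling

**Theorem 4.** Let $d=1+p$, and let $G$ be the product of a normal and an inverse Wishart law. Let $g_\xi$ be the random density above, in dimension $p$ and with smoothness $\gamma>0$. Take $f_0(y,x)=\phi(y)g_\xi(x)$. For almost every $\xi$, under the posterior:

(a) for $\Pi_{\rm com}$ and $p\ge2$: $\ n^{-\gamma/(2\gamma+p)}\lesssim d_1(f,f_0)\lesssim n^{-\gamma/(2\gamma+p)}$;

(b) for $\Pi_{\rm hier}$: $\ d_1(f,f_0)\gtrsim n^{-3\gamma/(2\gamma+p)}$;

(c) for $\Pi_{\rm std}$: $\ d_1(f,f_0)\gtrsim n^{-(3\gamma+1)/(2\gamma+p+2)}$.

Here the true conditional density is $N(0,1)$ for every $x$. Since $g_\xi\le2\phi$, Corollary 5.1 of Norets and Pati applies with every smoothness index, so their conditional model has rate $n^{-1/2+o(1)}$. In (a), the joint model inherits the whole nonparametric rate of the covariate density. In (b) and (c), it is polynomially slower than the conditional model whenever $p>4\gamma$.

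## 3. Two lemmas on finite mixtures

From now on $n$ is large, and constants $c,C$ do not depend on $f_0\in\mathcal D$. Put
$$R=(\log n)^{2/\tau},\qquad \mathbb B=\{|z|\le R\}.$$
Then $R\ge\log^2n$ and $P_0(\mathbb B^c)\le n^{-3}$. For sub-probability densities, $H^2(f,g)\le\|f-g\|_1\le2H(f,g)$. Also, since $f\le2g+2(\sqrt f-\sqrt g)^2$,
$$\int uf\le2\int ug+2H^2(f,g)\qquad\text{whenever }0\le u\le1.\tag{1}$$

An *atom* $\theta=(\mu,\Sigma)$ always refers to the actual mean and covariance of a component, so for $\Pi_{\rm hier}$ it includes the factor $b$. Call it *regular* if $|\mu|\le R$ and the eigenvalues of $\Sigma$ lie in $[n^{-8},R^2]$. A normal law with $|\mu|\le R$ and $\|\Sigma\|\le R^2$ has mass at most $1/n$ outside $\{|z|\le R^2\}$.

Let $\mathcal M(K)$ be the set of sub-probability mixtures of at most $K$ atoms with $|\mu|\le n$ and eigenvalues in $[n^{-8},n]$. Near such an atom, the parameter derivatives of $\phi_\theta$ have $L_1$ norm at most $Cn^8$. Hence
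$$|\theta-\theta'|\le n^{-20}\ \Longrightarrow\ \|\phi_\theta-\phi_{\theta'}\|_1\le Cn^{-12}.\tag{2}$$

**Lemma 1.** Let $1\le K\le n$.

(a) $\mathcal M(K)$ has a $1/n$-net in $L_1$ with at most $n^{CK}$ points.

(b) There is a family $\mathcal S$ of at most $n^{CK}$ sets, each of $P_0$-probability at most $1/n$, with the following property. Given any $K$ atoms, some $S\in\mathcal S$ has mass at least $1/4$ under each irregular one.

(c) Let $f$ be a normal mixture with $H(f,f_0)\le\varepsilon$, where $\varepsilon\ge n^{-1/2}$. Among any $K$ of its atoms, the irregular ones have total weight at most $16\varepsilon^2$.

*Proof.* (a) Round the weights down to multiples of $n^{-3}$ and discretize the atoms using (2).

(b) Consider slabs $\{|u\cdot z-t|\le3n^{-4}\}$, with $u$ in an $n^{-4}/R$-net of the unit sphere and $t$ in an $n^{-4}$-net of $[-R,R]$. Let $\mathcal S$ consist of the unions of $\mathbb B^c$ with $K$ such slabs. Then $P_0(S)\le n^{-3}+CKR^{d-1}n^{-4}\le1/n$.

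If $|\mu|>R$ or $\|\Sigma\|>R^2$, a one-dimensional projection shows that $\phi_{\mu,\Sigma}$ gives $\mathbb B^c$ mass at least $1/4$. Any other irregular atom has standard deviation below $n^{-4}$ in some direction $u$. It then gives mass above $1/2$ to $\{|u\cdot(z-\mu)|\le n^{-4}\}$, and the part of this set inside $\mathbb B$ lies in one of our slabs.

(c) Apply (1) to the indicator of the set $S$ from (b). ∎

**Lemma 2 (compression).**

(a) Let $\|\Sigma\|\le R^2$, and let $Q$ be a sub-probability measure with $Q\{|u|>R^2\}\le1/n$. There is a sub-probability measure $Q'$ on $\{|u|\le R^2\}$ with $\lesssim(\det\Sigma)^{-1/2}$ atoms such that $\|\phi_{0,\Sigma}*(Q-Q')\|_1\le2/n$.

(b) A sub-probability mixture of regular atoms with $\sum_j\Lambda(\Sigma_j)\le A$, where $1\le A\le n$, is within $2/n$ in $L_1$ of $\mathcal M(K)$ for some $K\lesssim A^{d/(d+\kappa)}$.

*Proof.* (a) This is the local moment matching of Ghosal and van der Vaart (2007). Discard the mass outside $\{|u|\le R^2\}$ and change variables by $\Sigma^{-1/2}$. The ball becomes an ellipsoid covered by $CR^{2d}(\det\Sigma)^{-1/2}$ disjoint unit cubes.

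Let $m=\lceil\log n\rceil$. On each cube, Carathéodory's theorem replaces $Q$ by a measure with at most $m^d+1$ atoms in the ellipsoid and the same moments of degree below $m$. For a unit vector $v$, orthogonality of the Hermite polynomials gives $\|\partial_v^m\phi\|_1\le\sqrt{m!}$. Taylor expansion of $u\mapsto\phi(\cdot-u)$ in $L_1$ therefore bounds the total error by $2d^{m/2}/\sqrt{m!}\le1/n$.

(b) Put $\sigma=A^{-1/(d+\kappa)}$. At most $A\sigma^\kappa=\sigma^{-d}$ atoms have an eigenvalue below $\sigma^2$. Keep these. Every other component equals $\phi_{0,\sigma^2I}*N(\mu_j,\Sigma_j-\sigma^2I)$, so (a) replaces all of them together by $\lesssim\sigma^{-d}$ atoms. ∎

Part (b) explains the inefficiency of $\Pi_{\rm std}$: a cost of $A$ buys only about $A^{d/(d+\kappa)}$ effective parameters.

## 4. The marginal likelihood

Let $D_n=\int\prod_{i\le n}(f/f_0)(Z_i)\,d\Pi(f)$. Say that a density $f$ has *floor* $L\ge1$ if $f\ge e^{-L}f_0$ on $\mathbb B$. For such $f$,
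$$\int_{\mathbb B}(f_0/f)^{1/L}f_0\le\exp\{C(H^2(f,f_0)+n^{-3})\}.\tag{3}$$

To prove (3), put $\lambda=1/L$. For $u\ge e^{-L}$,
$$u^{-\lambda}\le1-\lambda(u-1)+C(\sqrt u-1)^2 .$$
For $u\ge1/4$ this is Taylor's theorem in $\sqrt u$, and for $u<1/4$ the left side is at most $e$. Set $u=f/f_0$ and integrate against $f_0$ over $\mathbb B'=\mathbb B\cap\{f_0>0\}$. The linear term contributes at most $\int_{\mathbb B'^c}f$, which is at most $2n^{-3}+2H^2(f,f_0)$ by (1).

We also need a crude bound. With fixed positive prior probability, $w_1\ge1/2$ and the first atom has $|\mu|\le1$ and eigenvalues in $[1,2]$. Then $f$ has floor $R^2$. Hence
$$D_k\ge c\,e^{-kR^2}\quad\text{whenever }Z_1,\dots,Z_k\in\mathbb B.\tag{4}$$

**Proposition 1.** There is $t_1\ge2$ such that the following holds for all $\varepsilon\ge n^{-1/2}$. With $A=A(f_0,\varepsilon)$ and $T=(A+n\varepsilon^2)(\log n)^{t_1}$,
$$P_0(D_n<e^{-T})\le2/n.$$
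If $A\le n/2$, then also $\Pi\{H(f,f_0)\le C\varepsilon\}\ge e^{-T}$.

*Proof.* If $A>n/2$, or if $\varepsilon$ exceeds a small constant, the first claim follows from (4). In the latter case the second claim is trivial. So assume neither, and take a mixture $f^*$ with cost at most $2A$, with $K\le n$ atoms, and with $H(f^*,f_0)\le\varepsilon$.

*Adding a floor.* Delete the irregular atoms, which have weight at most $16\varepsilon^2$. Rescale the remaining weights to sum to $1-1/n$, and share the weight $1/n$ equally among new atoms, chosen as follows.

* For $\Pi_{\rm std}$ and $\Pi_{\rm hier}$, add the single atom $(0,I)$.
* For $\Pi_{\rm com}$, add atoms with the common covariance $\Sigma$, centred on a 1-net of $\mathbb B$ in the norm $|\Sigma^{-1/2}\cdot|$.

In the second case at most $CR^d(\det\Sigma)^{-1/2}$ atoms are needed, and this is at most $CR^dK$. Indeed, $f^*$ gives mass at least $c$ to the union of the $K$ unit balls, in that norm, around its means. By (1), so does $f_0$, with a smaller $c$. Since $f_0\le B$, we get $K(\det\Sigma)^{1/2}\ge c$.

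We obtain a mixture $\sum_{j\le J}v_j\phi_{\theta_j^*}$ with positive weights, regular atoms and cost $\lesssim A$. It is within $C\varepsilon^2$ of $f^*$ in $L_1$. Moreover $J\le n^2$, and each added atom has weight at least $n^{-3}$.

*A prior event.* Let $U$ be the event that, for all $j\le J$, the $j$th atom is within $n^{-20}$ of $\theta_j^*$ and $V_j$ is within $n^{-20}$ of $v_j/(v_j+\dots+v_J)$. Coupling the two stick-breaking schemes shows that on $U$ the weight sequences differ by at most $2Jn^{-20}$ in $\ell_1$. By (2), every $f$ in $U$ has $H(f,f_0)\le C\varepsilon$. The added atoms give it floor $R^2$.

Each condition on a $V_j$ has probability at least $n^{-C}$. The conditions on the atoms have the following probabilities.

* For $\Pi_{\rm std}$, atom $j$ has probability at least $n^{-C}\exp\{-CR^C\Lambda(\Sigma_j^*)\}$.
* For $\Pi_{\rm com}$, the covariance has probability at least $n^{-C}e^{-C\Lambda(\Sigma)}$, and each mean at least $n^{-C}e^{-CR^2}$.
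* For $\Pi_{\rm hier}$, the event $b\in[n^{-8},2n^{-8}]$ has probability at least $n^{-C}$. Given such $b$, the eigenvalues of $\Sigma_j^*/b$ lie in $[1/2,n^9]$, so each atom has probability at least $n^{-C}e^{-CR^C}$.

In every case $-\log\Pi(U)\lesssim A$, which gives the second claim.

*The likelihood.* Let $L=R^2$. Jensen's inequality for $u\mapsto u^{-1/L}$ and (3) give
$$E_0\Big[(D_n/\Pi(U))^{-1/L}\,\mathbf 1\{\text{all }Z_i\in\mathbb B\}\Big]\le e^{Cn\varepsilon^2}.$$
By Markov's inequality, $D_n\ge\Pi(U)\exp\{-L(Cn\varepsilon^2+\log n)\}$ with probability at least $1-2/n$. ∎

For $T\ge\log^2n$ put $M=\lceil T\rceil$. Following the stick-breaking sieve of Shen, Tokdar and Ghosal (2013), define the event
$$\Omega_T=\Big\{\sum_{j>M}w_j\le1/n,\ \text{ and the first $M$ atoms have cost at most }C_1T\Big\}.$$
The variables $-\alpha\log(1-V_j)$ are standard exponential. So the first condition fails with probability at most $(\alpha\log n)^M/M!\le e^{-2T}$. For large $C_1$, Chernoff's bound and the exponential moment of $\Lambda$ give the same bound for the second. Thus
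$$\Pi(\Omega_T^c)\le2e^{-2T}.\tag{5}$$
Truncating a mixture after $M$ atoms and renormalizing shows that
$$\Omega_T\cap\{H(f,f_0)\le\varepsilon\}\ne\emptyset\ \Longrightarrow\ A\big(f_0,\varepsilon+\sqrt{2/n}\big)\le C_1T.\tag{6}$$

**Proposition 2.** Let $T\ge\log^2n$ and $\eta^2=C_2T(\log n)/n$, with $C_2$ a large constant. Then
$$E_0\Pi_n\big(\Omega_T^c\cup\{H(f,f_0)>\eta\}\big)\le P_0(D_n<e^{-T})+1/n.$$

*Proof.* On $\{D_n\ge e^{-T}\}$, the set $\Omega_T^c$ contributes at most $e^T\Pi(\Omega_T^c)\le2e^{-T}$. For the rest we may assume $M\le n$, since otherwise $\eta>\sqrt2$.

Let $f$ be in $\Omega_T$ with $H(f,f_0)>\eta$. There are two cases.

* The irregular atoms among the first $M$ have weight at least $\eta^2/8$. Then $f$ lies in $\{f':\int_Sf'\ge\eta^2/32\}$ for some $S\in\mathcal S$. By (1), this convex set is at Hellinger distance at least $\eta/10$ from $f_0$.
* Otherwise, $f$ lies in the $L_1$ ball of radius $\eta^2/4$ around a point of the net of $\mathcal M(M)$. The densities in this ball form a convex set of Hellinger diameter at most $\eta/\sqrt2$. So it too is at distance at least $\eta/10$ from $f_0$.

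Thus $n^{CM}$ convex sets, each at distance at least $\eta/10$ from $f_0$, cover all such $f$.

We use the Le Cam–Birgé theorem (Ghosal and van der Vaart, 2017, Appendix D): a convex set at Hellinger distance $r$ from $f_0$ can be tested against $f_0$ with both error probabilities at most $e^{-nr^2/2}$. Take the maximum of these tests. On $\{D_n\ge e^{-T}\}$, the remaining expected posterior mass is at most $(n^{CM}+e^T)e^{-n\eta^2/200}$. This is below $1/(2n)$ for large $C_2$. ∎

## 5. Proofs of Theorems 1 and 2

### Proof of Theorem 1

**4 ⇒ 1, 2, 3.** Apply Proposition 1 with $\varepsilon=\varepsilon_n$, so that $T\lesssim n^{1-2\rho}$. This gives 3. Proposition 2 then gives $E_0\Pi_n\{H(f,f_0)>\eta\}\le3/n$ with $\eta\lesssim n^{-\rho}$, which is 1. Convexity of $H^2$ gives $E_0H^2(\hat f_n,f_0)\le\eta^2+6/n$, which is 2.

**3 ⇒ 4.** Take $T=n\varepsilon_n^2$. By (5), the ball of radius $\varepsilon_n$ meets $\Omega_T$. Apply (6).

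**1 ⇒ 4.** Let $a_n=\sup_{f_0\in\mathcal F}A(f_0,2\varepsilon_n)$. Take any $\varepsilon\ge n^{-1/2}$ and the corresponding $T$ from Proposition 1. The expected posterior mass of $\Omega_T$ is at least $1-3/n$. By statement 1, that of the ball of radius $\varepsilon_n$ is at least $1/2$. So the two events meet, and (6) gives constants $t_2,n_0$ with
$$A(f_0,2\varepsilon_n)\le(\log n)^{t_2}\big(A(f_0,\varepsilon)+n\varepsilon^2\big)\qquad(n\ge n_0,\ f_0\in\mathcal F).$$
Taking $\varepsilon=\sqrt2$ shows that $a_n$ is finite for $n\ge n_0$.

Now take $\varepsilon=2\varepsilon_m$, where $m=\lfloor n(\log n)^{-(t_2+1)/(1-2\rho)}\rfloor$. For $u_n=a_n/n^{1-2\rho}$ we obtain, for some $t_3$ and all large $n$,
$$u_n\le\frac{u_m}{\log n}+(\log n)^{t_3}.$$
Since $n_0\le m<n$ for large $n$, induction gives $u_n\le C(\log n)^{t_3}$. This is 4.

**2 ⇒ 1.** We use the chain rule, as in Yang and Barron (1999):
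$$D_n=\prod_{k=0}^{n-1}(\hat f_k/f_0)(Z_{k+1}).$$

We first show that the $\hat f_k$ have a floor. Let $\zeta$ equal $0$, $b$ and $\|\Sigma\|$ for $\Pi_{\rm std}$, $\Pi_{\rm hier}$ and $\Pi_{\rm com}$ respectively. By the Pólya urn, observation $k+1$ comes from a fresh atom with probability $\alpha/(\alpha+k)$. Given the hyperparameter, its density at $z\in\mathbb B$ is then at least $e^{-CR^C}(1+\zeta)^{-d/2}$. To see this, integrate over $|\mu-z|\le1$ and, for the first two priors, over draws $\Sigma_j$ with eigenvalues in $[1,2]$. So $\hat f_k$ has a floor $L\lesssim1$ whenever $\Pi_k(\zeta>e^{4R^2})\le1/2$.

This condition holds for $k=0$. For $1\le k<n$, (4) gives
$$E_0\Pi_k(\zeta>e^{4R^2})\le n^{-2}+Ce^{kR^2}\int_{\zeta>e^{4R^2}}\Big(\int_{\mathbb B}f\Big)^k\,d\Pi(f)\le2n^{-2}.$$
For $\Pi_{\rm hier}$, the last step holds because the prior mass of the domain is below $e^{-n^2}$. For $\Pi_{\rm com}$, it holds because $\int_{\mathbb B}f\le Re^{-2R^2}$ on the domain. Let $F_k$ be the event that $\hat f_k$ has floor $L$. Then all the $F_k$, $k<n$, hold with probability at least $1-4/n$.

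Write $H_k=H(\hat f_k,f_0)$. By (3) and successive conditioning,
$$E_0\prod_{k<n}\Big[\mathbf 1_{F_k}\,\mathbf 1_{\mathbb B}(Z_{k+1})\,(f_0/\hat f_k)^{1/L}(Z_{k+1})\,e^{-C(H_k^2+n^{-3})}\Big]\le1.$$
So, with probability tending to 1,
$$-\log D_n\le CL\Big(\sum_{k<n}H_k^2+\log n\Big).$$
By statement 2 and Markov's inequality, the right side is $\lesssim n^{1-2\rho}$ with probability tending to 1, uniformly on $\mathcal F$. Proposition 2 now gives 1. ∎

### Proof of Theorem 2

Let $\rho=1/(2+a)$, so that $1-2\rho=a\rho$. By Theorem 1, each $f_0\in\mathcal F$ is within $\varepsilon_n\lesssim n^{-\rho}$ of a mixture with $\sum_j\Lambda(\Sigma_j)\lesssim n^{a\rho}$. Delete its irregular atoms by Lemma 1(c), and compress the rest by Lemma 2(b). Then $f_0$ is within Hellinger distance $C\varepsilon_n$ of $\mathcal M(K_n)$, where $K_n\lesssim n^{a'\rho}$.

Lemma 1(a) now gives (b).

For (a), renormalize the approximant, and put $\rho'=1/(2+a')$. Given a sample size $N$, choose $n=\lceil N^{\rho'/\rho}\rceil$. The approximant has error $\lesssim N^{-\rho'}$ and has $\lesssim N^{a'\rho'}=N^{1-2\rho'}$ atoms. This is statement 4 for $\Pi_{\rm hier}$. ∎

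## 6. Proof of Theorem 3

**Upper bounds.** We use a deconvolution kernel, as in Naulet and Rousseau (2016). Let $\chi$ be a real function whose Fourier transform is smooth, compactly supported and equal to 1 near the origin. Define $\tilde\chi$ by $\phi*\tilde\chi=\chi$, and write $\chi_h=h^{-d}\chi(\cdot/h)$ and $\tilde\chi_h=h^{-d}\tilde\chi(\cdot/h)$.

Let $f_0=r\phi\in\mathcal H^\beta(L_0)$ and $q=r*\tilde\chi_h$. As $h\to0$, uniformly, $q=r+o(1)$ and
$$\phi_{0,h^2I}*q=r*\chi_h=r+O(h^\beta).$$
In particular $0\le q\le2L_0$ for small $h$. With $\sigma^2=h^2/(1+h^2)$,
$$\phi(z)\,(\phi_{0,h^2I}*q)(z)=\int\phi_{u/(1+h^2),\,\sigma^2I}(z)\;q(u)\,\phi_{0,(1+h^2)I}(u)\,du.$$
The right side is a positive location mixture whose mixing measure has Gaussian tails. Since $r\ge1/L_0$, it is within $Ch^\beta$ of $f_0$ in Hellinger distance.

Normalize and apply Lemma 2(a). This gives a mixture with covariance $\sigma^2I$, with $\lesssim h^{-d}$ atoms, and with error $C(h^\beta+n^{-1/2})$. Its cost is $\lesssim h^{-D}$ for each prior. Taking $h=n^{-1/(2\beta+D)}$ proves statement 4.

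Propositions 1 and 2 and Lemma 1(c) now supply deterministic $T\lesssim n^{1-2\rho}$ and $n^{-\rho}\le\varepsilon\lesssim n^{-\rho}$ such that, under the posterior,
$$\begin{gathered}\Omega_T\text{ holds},\qquad H(f,f_0)\le\varepsilon,\\ \text{the regular atoms among the first }M\text{ have weight}\ge1-17\varepsilon^2.\end{gathered}\tag{7}$$
The upper bounds follow, since $d_1(f,f_0)\le2\|f-f_0\|_1\le4H(f,f_0)$.

**Lemma 3.** Let $\mathcal N_n$ be deterministic finite sets of integrable functions with $\log|\mathcal N_n|\le K_n$, where $n^c\le K_n\le n^C$. For almost every $\xi$ and all large $n$,
$$\min_{g\in\mathcal N_n}\|f_\xi-g\|_1\ge c'K_n^{-\beta/d}(\log n)^{-2}.$$

*Proof.* Take the least $j$ with $N=2^{jd}\ge16K_n$, and condition on the signs at all other levels. Put $r=\delta_0\|\psi\|_1j^{-2}2^{-j\beta}/4$. Two sign patterns at level $j$ that differ in more than $N/4$ places give densities more than $2r$ apart in $L_1$.

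So the patterns with $\|f_\xi-g\|_1\le r$ lie in a Hamming ball of radius $N/4$. By Hoeffding's inequality, this ball has probability at most $e^{-N/8}$. A union bound over $g$ gives $e^{-K_n}$, which is summable in $n$. Apply the Borel–Cantelli lemma. ∎

**Lower bounds.** On the event (7), $f$ is within $C\varepsilon^2$ in $L_1$ of $\mathcal M(K)$ for a deterministic
$$K\lesssim T^{d/D}\lesssim n^{\rho d/\beta}.$$
When $D=d$, take $K=M$. For $\Pi_{\rm std}$, use Lemma 2(b). For $\Pi_{\rm com}$ with $\kappa>d$, use Lemma 2(a) and $(\det\Sigma)^{-1/2}\le(C_1T)^{d/\kappa}$.

By Lemmas 1(a) and 3, the $L_1$ distance from $f_\xi$ to $\mathcal M(K)$ is $\gtrsim n^{-\rho}$. Since $\varepsilon^2$ is polynomially smaller, $\|f-f_\xi\|_1\gtrsim n^{-\rho}$.

For the conditional loss, note that $g_0=\phi$ for every $\xi$. For each point of the net of $\mathcal M(K)$, choose a positive probability density within $C\varepsilon^2$ of it, if one exists. These choices do not depend on $\xi$. On (7), $f$ is within $2C\varepsilon^2$ of a chosen density $f'$.

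Let $f_X$ be the $x$-marginal of $f$. Then
$$\int\|f(\cdot|x)-f'(\cdot|x)\|_1\,f_X(x)\,dx\le2\|f-f'\|_1 .$$
Since $H(f_X,g_0)\le\varepsilon$, inequality (1) gives $d_1(f,f')\le C'\varepsilon^2$. Lemma 3, applied to the functions $f'(y|x)\phi(x)$, gives $d_1(f',f_\xi)\gtrsim n^{-\rho}$. The triangle inequality completes the proof. ∎

## 7. Proof of Theorem 4

The proof has two parts. Fitting the covariates forces the posterior to use components that are narrow in $x$. Each such component has its own mean for $y$, which is learned only from the observations allocated to it.

Define $D$ as in Theorem 3, with $p$ in place of $d$ and $\kappa=2$. Put
$$\rho=\gamma/(2\gamma+D),\qquad N=n^{\rho p/\gamma}.$$
Multiplying the approximation of $g_\xi$ from Section 6 by $\phi(y)$ proves statement 4 for $f_0$. Hence (7) holds under the posterior, and the upper bound in (a) follows.

Augment the posterior with the allocation of observations to atoms. "With high probability" refers to the joint law of the data and this augmented posterior. For atom $j$ we write:

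* $\phi_j$ for its density and $\phi_j^X$ for its $x$-marginal;
* $v_j$ for the square root of the determinant of its $x$-covariance;
* $\sigma_j^2$ for its conditional variance of $y$ given $x$;
* $n_j$ for the number of observations allocated to it.

### Step 1. Narrow components carry weight

We claim that on (7) the regular atoms with $j\le M$ and $v_j\le v$ have total weight at least $W$, for deterministic $W$ and $v$ satisfying
$$\begin{aligned}&W=1/2,&&v\lesssim1/N&&\text{for }\Pi_{\rm com},\\&W=\varepsilon,&&v\lesssim n^{2\rho}/N&&\text{for }\Pi_{\rm std}\text{ and }\Pi_{\rm hier}.\end{aligned}\tag{8}$$

Take $K=\lfloor N/(\log n)^t\rfloor$ with $t$ large. Lemmas 1(a) and 3, in dimension $p$, show that for almost every $\xi$ and large $n$,
$$\inf_{g\in\mathcal M(K)}\|g_\xi-g\|_1\ge10\varepsilon.\tag{9}$$
On the other hand, $\|f_X-g_\xi\|_1\le2\varepsilon$ on (7).

For $\Pi_{\rm com}$, all the $v_j$ are equal. By Lemma 2(a), $f_X$ is within $19\varepsilon^2$ of $\mathcal M(K')$ for some $K'\lesssim1/v_1$. Then (9) forces $K'>K$, which gives (8).

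For the other two priors, set $v=(2R^2)^p/(K\varepsilon^2)$. Let $g'=\sum w_j\phi_j^X$, summed over the regular atoms with $j\le M$ and $v_j>v$. We use Maurey's sampling argument (Pisier, 1981). Draw $K$ independent functions, each equal to such a $\phi_j^X$ with probability $w_j$ and to zero otherwise. Their average $g''$ lies in $\mathcal M(K)$, and $E\|g''-g'\|_2^2\le1/(Kv)$.

Cauchy–Schwarz on $\{|x|\le R^2\}$ shows that some realization has $\|g''-g'\|_1\le\varepsilon+2/n$. By (9), the regular atoms with $j\le M$ that were left out of $g'$ have weight at least $7\varepsilon-19\varepsilon^2\ge\varepsilon$. This proves (8).

Now define
$$J=\{j\le M:\ w_j\ge W/(2M),\ v_j\le v,\ \sigma_j\le R\}.$$
With high probability, $\sum_{j\in J}w_j\ge W/2$. Every $j\in J$ has $nw_j\gtrsim n^\rho$.

### Step 2. The means for $y$ remain random

Given the data, the hyperparameter and the latent atoms of the observations, the occupied weights and the total remaining weight are Dirichlet with parameters $(n_j)$ and $\alpha$ (Ferguson, 1973). Represent them as normalized gamma variables. With high probability, each gamma variable differs from its mean by at most a tenth of that mean plus $C\log n$, and their sum is $n(1+o(1))$. Hence, with high probability,
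$$nw_j/2\le n_j\le2nw_j\qquad\text{for all }j\in J.\tag{10}$$

Let $\mathcal G$ be generated by the data, the allocations and all parameters except the $y$-coordinates $\mu_j^y$ of the means. The set $J$, the marginal $f_X$ and the event (10) are $\mathcal G$-measurable.

By conjugacy, given $\mathcal G$ the $\mu_j^y$ are independent normal variables with precision $n_j/\sigma_j^2+c_0$. Here $c_0$ is the prior conditional precision. Put
$$U_j=\big(\mu_j^y-E[\mu_j^y\mid\mathcal G]\big)/\sigma_j.$$
On (10), for $j\in J$, the precision of $U_j$ lies in $[nw_j/2,\,3nw_j]$. So $\max_{j\in J}|U_j|\le1/2$ with high probability. Conditionally on $\mathcal G$ and on this last event, all the $U_j$ remain independent, and for $j\in J$ the density of $U_j$ is at most $C\sqrt{nw_j}$.

### Step 3. The fluctuations do not cancel

We work on (10), under the conditioning just described. We can write
$$\phi_j(z)=\phi_j^X(x)\,\sigma_j^{-1}\phi\big(u_j(z)-U_j\big),$$
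where $u_j$ is a $\mathcal G$-measurable affine function. Let $E_j$ be the set of $z$ such that $1\le u_j(z)\le2$ and $x$ lies in the unit Mahalanobis ball of $\phi_j^X$. Its volume is a constant times $v_j\sigma_j$. Define the $\mathcal G$-measurable functions
$$q=\sum_{j\in J}\frac{w_j}{v_j\sigma_j}\mathbf 1_{E_j},\qquad\omega=\min(q,1)\,\mathbf 1\{f_X\le4g_\xi\}.$$

For $j\in J$ and $z\in E_j$, the derivative of $w_j\phi_j(z)$ with respect to $U_j\in[-1/2,1/2]$ is at least $cw_j/(v_j\sigma_j)$. So the random variable $w_j\phi_j(z)$ has density at most $Cv_j\sigma_j\sqrt{n/w_j}$.

We use an inequality of Bobkov and Chistyakov (2014): if independent real random variables have densities bounded by $m_j$, then their sum has a density bounded by $(e/\sum_jm_j^{-2})^{1/2}$. Adding further independent terms cannot increase the bound. Since $v_j\sigma_j\le vR$ on $J$, the variable $f(z)$ has density at most $C\sqrt{nvR/q(z)}$.

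Put $\delta=1/(\sqrt{nvR}\,\log n)$. Because $\omega\le\sqrt q$, for every $z$ with $\omega(z)>0$ the conditional probability of
$$|f(z)-\phi(y)f_X(x)|\le\delta\,\omega(z)$$
is at most $C/\log n$. By Fubini's theorem and Markov's inequality, with conditional probability at least $1-2C/\log n$, this inequality fails on a set carrying at least half of the measure $\omega\,dz$. Since $g_\xi/f_X\ge1/4$ wherever $\omega>0$, we obtain, with high probability,
$$d_1(f,f_0)=\int|f(z)-\phi(y)f_X(x)|\,\frac{g_\xi(x)}{f_X(x)}\,dz\ \ge\ \frac\delta8\int\omega .$$

### Step 4. Conclusion

With high probability, $\int q\ge cW$, $q\le Cf$ and $H(f,f_0)\le\varepsilon$. On $\{f>4f_0\}$ we have $f\le4(\sqrt f-\sqrt{f_0})^2$, and similarly for the marginals. So the set
$$\{f>4f_0\}\cup\{f_X>4g_\xi\}$$
has $f$-mass at most $8\varepsilon^2$. Off this set $q\le4CB$, and hence $\omega\ge cq$. Therefore $\int\omega\ge cW-C\varepsilon^2\ge c'W$. We conclude that, under the posterior,
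$$d_1(f,f_0)\gtrsim W/\sqrt{nv}.$$

Now insert (8). For $\Pi_{\rm com}$ with $p\ge2$, the bound is $\sqrt{N/n}=n^{-\gamma/(2\gamma+p)}$, which is (a). For the other priors it is $n^{-2\rho}\sqrt{N/n}$. This gives (b) when $D=p$ and (c) when $D=p+2$. ∎

## 8. Scope

We determine exponents, not powers of $\log n$. Densities with polynomial tails are not covered. The lower bounds in Theorem 4(b) and (c) are not claimed to be sharp, and they show suboptimality only when $p>4\gamma$.
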